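\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathring{I\!I}}

\title{\textbf{The Generalized Willmore Conjecture\\ in the Middle Degrees}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Guo, Li and Wang conjectured that the Willmore torus $W_{k,l}$ has the least M\"obius volume among embeddings of $S^k\times S^l$ in $S^{k+l+1}$. We prove this for $S^k\times S^k$ and $S^k\times S^{k+1}$ for every $k\ge2$. When $m=k+l$ is large, we prove it for all $k$ with $0.35m\le k\le0.65m$. The minimizer is unique up to M\"obius transformations, and the only topological hypothesis needed is nonzero homology in degree $k$. For all $2\le k\le l$ the conjectured bound holds up to the factor $e^{-1/(12k)}$. The proofs use a minimax function on the ambient sphere and the recent solution of the Solomon--Yau conjecture.
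\end{abstract}

\section{Introduction}

A submanifold can be distinguished by its symmetry or by an extremal property, and geometers have long expected the two criteria to select the same objects. In M\"obius geometry, Li, Ma, Wang and Xie \cite{LMWX} classified the homogeneous submanifolds of dimension at least three that are extremal for a pointwise inequality, the DDVV inequality. Here we take up the global side of this theme. We ask whether the simplest M\"obius homogeneous hypersurfaces minimize the volume of the M\"obius metric in their topological type.

\begin{Definition}
Let $M^m\subset S^{m+1}$ be a closed hypersurface with trace-free second fundamental form $\II$. Its \emph{Willmore energy} is
\[
\W(M)=\int_M|\II|^m\,dA .
\]
Up to a constant factor, this is the volume of the M\"obius metric \cite{Wa}.
\end{Definition}

\begin{Example}\label{ex1}
Let $k+l=m$ and $a^2+b^2=1$. The product $S^k(a)\times S^l(b)$ has energy $(kl/m)^{m/2}|S^k||S^l|\,a^{-l}b^{-k}$. This is least exactly for the \emph{Willmore torus}
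\[
W_{k,l}=S^k\big(\sqrt{l/m}\big)\times S^l\big(\sqrt{k/m}\big),\qquad
\W(W_{k,l})=k^{l/2}\,l^{k/2}\,|S^k||S^l| .
\]
\end{Example}

\begin{Example}\label{ex2}
The Gauss image of $W_{k,l}$ is the minimal Clifford hypersurface $S^k(\sqrt{k/m})\times S^l(\sqrt{l/m})$. We denote its area by $\A_{k,l}$.
\end{Example}

The \emph{generalized Willmore conjecture} of Guo, Li and Wang \cite{GLW} states that $\W(M)\ge\W(W_{k,l})$ for every embedded hypersurface $M$ of the topological type of $S^k\times S^l$. For $k=l=1$ this is the Willmore conjecture, proved by Marques and Neves \cite{MN}. The case $k=l=2$ was considered earlier by Kobayashi \cite{Ko}. Pinkall \cite{Pi} used Morse theory to bound $\W$ from below in terms of Betti numbers, but his bounds are not attained by $W_{k,l}$. The Willmore tori are stable \cite{GLW}, and they are characterized among critical points by a pinching condition \cite{Li}. The problem is still listed as a conjecture in \cite[Conjecture 3.6]{NWX}, and we know of no earlier solution for any $k,l\ge2$.

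Our main theorems are the following. In all three, $2\le k\le l$, $m=k+l$, and $M^m\subset S^{m+1}$ is a smooth closed connected embedded hypersurface with
\[
H_k(M;\mathbb F)\neq0\quad\text{for some field }\mathbb F .
\]

\begin{Theorem}\label{thA}
If $l=k$ or $l=k+1$, then $\W(M)\ge\W(W_{k,l})$. Equality holds if and only if $M$ is M\"obius equivalent to $W_{k,l}$.
\end{Theorem}

\begin{Theorem}\label{thB}
There is an integer $m_0$ such that the conclusions of Theorem~\ref{thA} hold whenever $m\ge m_0$ and $k\ge0.35\,m$.
\end{Theorem}

\begin{Theorem}\label{thC}
For all $2\le k\le l$ we have $\W(M)\ge e^{-1/(12k)}\,\W(W_{k,l})$.
\end{Theorem}

These results do not settle the whole conjecture. In the remaining cases with $k\ge2$, the bound of Theorem~\ref{thC} falls short by less than $4.1\%$. We have not computed $m_0$, and we do not treat $k=1$.

We use the solution of the Solomon--Yau conjecture, which is at present a preprint.

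\begin{Theorem}[\cite{OA}]\label{SY}
Let $j\ge2$. A closed connected minimal hypersurface of $S^{j+1}$ which is not totally geodesic has area at least $\min_{0<i<j}\A_{i,j-i}$.
\end{Theorem}

It enters only through Proposition~\ref{width}. For $l\le1.1k$, the proof of Theorem~\ref{thB} does not need it (Remark~\ref{indep}).

The paper is organized as follows. Section~2 collects the M\"obius invariants that we need.

In Section~3 we assign to each $p\in S^{m+1}$ the least radius at which a ball centered at $p$ carries a nonzero $k$-dimensional homology class of a region bounded by $M$. This is a minimax value of the kind used in symplectic topology \cite{Vi}. Its level sets have area controlled by $\W(M)$.

In Section~4 we move $M$ by M\"obius transformations. The level sets then form a family which plays the role of the canonical family of \cite{MN}. It yields a minimal hypersurface to which Theorem~\ref{SY} applies. This detects only the smallest Clifford area, so it is sharp only when $l\le k+1$.

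To reach the larger areas $\A_{k,l}$, in Section~5 we balance the minimax function by Hersch's method \cite{He} and use the second nonzero eigenvalue of the ambient sphere. The resulting integrand changes sign, and we control its negative part by pairing critical points. Section~6 proves the required pointwise estimates, and Section~7 completes the proofs.

\section{Hypersurface theory in M\"obius geometry}

Homology is taken with coefficients in $\mathbb F$. The hypersurface $M$ bounds two compact regions. By the Mayer--Vietoris sequence one of them, $U$, has $H_k(U)\ne0$. Let $\nu$ be its outward unit normal, and let $\lambda_1\le\dots\le\lambda_m$ be the eigenvalues of $d\nu$. At each point of $M$ and for $0<j<m$, put
\[
P(t)=\prod_{i\le k}(t-\lambda_i)\prod_{i>k}(\lambda_i-t),\qquad
I_j=(\lambda_j,\lambda_{j+1}),\qquad E_j=\max_{[\lambda_j,\lambda_{j+1}]}|P| .
\]
Thus $P>0$ on $I_k$ and $P<0$ on $I_{k\pm1}$. A M\"obius transformation with conformal factor $e^\phi$ replaces $\lambda_i$ by $e^{-\phi}(\lambda_i+\partial_\nu\phi)$ and $dA$ by $e^{m\phi}dA$. Hence
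\[
\E=\int_ME_k\,dA
\]
is a M\"obius invariant. We also set
\[
c_j=m^{-m/2}\Big(\frac{m-j}{j}\Big)^{(m-2j)/2},\qquad E=c_k|\II|^m .
\]
Then
\begin{equation}\label{norm}
\int_ME\,dA=c_k\W(M),\qquad \A_{k,l}=c_k\W(W_{k,l}).
\end{equation}

Let $\lambda_-$ be the mean of $\lambda_1,\dots,\lambda_k$, and let $\lambda_+$ be the mean of the other $\lambda_i$. Let $e_i$ be $\lambda_i$ minus the mean of its group, and write $\mathbf e=(e_i)$. Define $\tilde P(t)=(t-\lambda_-)^k(\lambda_+-t)^l$ on $[\lambda_-,\lambda_+]$ and $\tilde P=0$ elsewhere. A direct computation gives
\begin{equation}\label{Etilde}
\tilde E:=\max\tilde P=c_k\Big(\frac{kl}m(\lambda_+-\lambda_-)^2\Big)^{m/2},\qquad
E=c_k\Big(\frac{kl}m(\lambda_+-\lambda_-)^2+|\mathbf e|^2\Big)^{m/2}.
\end{equation}
By the inequality of arithmetic and geometric means, $P\le\tilde P$ on $I_k$. The same reasoning applies to every index $j$, so
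\begin{equation}\label{amgm}
E_k\le\tilde E\le E,\qquad E_j\le(c_j/c_k)\,E .
\end{equation}

\begin{Lemma}\label{rigid}
If $\tilde E=E$ everywhere and $\W(M)\le\W(W_{k,l})$, then $M$ is M\"obius equivalent to $W_{k,l}$.
\end{Lemma}

\begin{proof}
Since $M$ is not a sphere, it has non-umbilic points. Let $M'$ be a component of the set of such points. By \eqref{Etilde}, $M'$ has two principal curvatures, of multiplicities $k,l\ge2$. The M\"obius second fundamental form $B$ is trace-free and has constant length, so its eigenvalues are constant. For $i\ne j$ in the same eigenspace, the Codazzi equation of \cite{Wa} gives $C_j=B_{ii,j}-B_{ij,i}=0$. Thus the M\"obius form vanishes.

By \cite{LLWZ}, a connected hypersurface with vanishing M\"obius form and two constant M\"obius principal curvatures is M\"obius equivalent to an open part of one of the standard products
\[
S^j\times S^{m-j}\subset S^{m+1},\qquad S^j\times\R^{m-j}\subset\R^{m+1},\qquad S^j\times H^{m-j}\subset H^{m+1}.
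\]
In each model $|\II|$ is a positive constant, and the ambient metric dominates a multiple of the spherical one. Hence $|\II|$, computed in the sphere, is bounded away from zero on $M'$. So $M'$ is closed and $M'=M$. The model is therefore compact, and Example~\ref{ex1} finishes the proof.
\end{proof}

Put $\A_{\min}(m)=\min_i\A_{i,m-i}$ and $\Theta_m=\A_{\min}(m)/|S^m|$.

\begin{Lemma}\label{areas}
The minimum is attained at $i=\lfloor m/2\rfloor$. The sequence $\Theta_m$ decreases, $\Theta_4=3/2$, and for $2\le k\le l$
\[
e^{-1/(12k)}\A_{k,l}\le\A_{\min}(m),\qquad \A_{k,l}\le\tfrac32|S^m| .
\]
\end{Lemma}

\begin{proof}
Define $\mu(j)$ by $|S^j|(j/2\pi e)^{j/2}=\sqrt2\,e^{\mu(j)}$; the left side is the Gaussian density studied by Stone \cite{St}. Then
\[
\A_{k,l}=\sqrt2\,|S^m|\,e^{\mu(k)+\mu(l)-\mu(k+l)} .
\]
Binet's formula for $\log\Gamma(x+\frac12)$ gives
\[
\mu(j)=\int_0^\infty e^{-jt}\Big(\frac1t-\frac1{\sinh t}\Big)\frac{dt}{2t}.
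\]
So $\mu$ is positive, decreasing and convex, and $\mu(j)\le1/(12j)$. Convexity locates the minimum and shows that $\A_{k,l}/|S^{k+l}|$ decreases in each of $k$ and $l$. Its value at $k=l=2$ is $3/2$. Finally, $l\ge\lceil m/2\rceil$ gives $\log(\A_{k,l}/\A_{\min}(m))\le\mu(k)$.
\end{proof}

\section{The minimax function}

For $p\in S^{m+1}$ let $h_p=\operatorname{dist}(p,\cdot)-\pi/2$.

\begin{Definition}
The \emph{minimax function} $\tau:S^{m+1}\to[-\frac\pi2,\frac\pi2]$ of $U$ is
\[
\tau(p)=\inf\big\{\alpha:\ H_k(U\cap\{h_p\le\alpha\})\to H_k(U)\text{ is nonzero}\big\}.
\]
\end{Definition}

By the triangle inequality, $\tau$ is $1$-Lipschitz.

Call $p$ \emph{generic} if $\pm p\notin M$ and $h_p|_M$ is a Morse function with distinct critical values. Such points form an open set of full measure. For generic $p$ we apply Morse theory to $h_p$ on the manifold with boundary $U$. The points $\pm p$ can contribute only cells of dimension $0$ and $m+1$. A critical point $x$ of $h_p|_M$ contributes a cell exactly when $h_p$ increases into $U$ at $x$. This means that
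\[
p=\Psi(x,\alpha):=-\sin\alpha\;x+\cos\alpha\;\nu(x),\qquad \alpha=h_p(x)\in(-\tfrac\pi2,\tfrac\pi2).
\]
The Hessian of $h_p|_M$ at $x$ has eigenvalues $\lambda_i-\tan\alpha$. So the cell has dimension $j$ when $\tan\alpha\in I_j$. The Jacobian of $\Psi$ is $|J|$, where
\[
J(\alpha)=\cos^m\alpha\;P(\tan\alpha).
\]
Below, an integral in $\alpha$ over $I_j$ means the integral over $\{\tan\alpha\in I_j\}$.

\begin{Lemma}\label{density}
The push-forward under $\tau$ of the volume of $S^{m+1}$ is at most $\E\cos^m\alpha\,d\alpha$. Moreover, $\E\ge|S^m|\dim H_k(U)$.
\end{Lemma}

\begin{proof}
Let $Z$ be a Borel set, and let $N(p)$ count the $k$-cells attached at levels in $Z$. By the area formula,
\[
\int N\,dp=\int_M\int_{I_k}1_Z\,J\,d\alpha\,dA\le\E\int_Z\cos^m\alpha\,d\alpha .
\]
For generic $p$, a $k$-cell is attached at level $\tau(p)$. This gives the first claim. The total number of $k$-cells is at least $\dim H_k(U)$, and $\int\cos^m\alpha\,d\alpha=|S^{m+1}|/|S^m|$. This gives the second claim, which is essentially Pinkall's count \cite{Pi}.
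\end{proof}

Let $\mathbb B$ be the open unit ball of $\R^{m+2}$. For $w\in\mathbb B$ consider the M\"obius transformation
\[
\Phi_w(x)=\frac{1-|w|^2}{|x+w|^2}(x+w)+w,
\]
and let $\tau_w$ be the minimax function of $\Phi_w(U)$. For $q\in\partial\mathbb B$ put $\tau_q=h_q$.

\begin{Lemma}\label{family}
The map $w\mapsto\tau_w$ is continuous from $\overline{\mathbb B}$ to $C^0(S^{m+1})$.
\end{Lemma}

\begin{proof}
For $w,w'\in\mathbb B$ we have $|\tau_w-\tau_{w'}|\le\sup_x\operatorname{dist}(\Phi_w(x),\Phi_{w'}(x))$.

Now let $w\to q\in\partial\mathbb B$. Choose an open ball $D$ about $-q$ so small that $U\cap D$ is empty, a ball or a half-ball. Then $H_k(U\cap D)=0$, and $H_k(U\setminus D)\to H_k(U)$ is onto. Given $\epsilon>0$, the set $\Phi_w(U\setminus D)$ lies in the $\epsilon$-ball about $q$ once $w$ is close to $q$. A ball containing this $\epsilon$-ball carries all of $H_k(\Phi_w(U))$. A ball disjoint from it meets $\Phi_w(U)$ inside $\Phi_w(U\cap D)$, so it carries no nonzero class. Hence $|\tau_w-h_q|\le\epsilon$.
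\end{proof}

Note that the limit is the same whether or not $-q$ lies on $M$.

\section{The reduction to minimal hypersurfaces}

We first extend Theorem~\ref{SY} to varifolds by the usual dimension reduction. Recall that $m\ge4$, so $\Theta_m\le3/2$.

\begin{Lemma}\label{varifold}
Let $1\le j\le m$. A nonzero stationary integral $j$-varifold $V$ in $S^{j+1}$ of mass less than $\Theta_m|S^j|$ is an equator of multiplicity one.
\end{Lemma}

\begin{proof}
We use induction on $j$. By the monotonicity formula for the cone over $V$, every density of $V$ is less than $\Theta_m$. Consider a tangent cone of $V$. If $j=1$, it has fewer than three rays, counted with multiplicity, so it is a line. If $j\ge2$, the inductive hypothesis applies to its link, so it is a hyperplane of multiplicity one.

By Allard's theorem \cite{Al}, $V$ is a smooth closed minimal hypersurface of multiplicity one. It is connected, since each component has area at least $|S^j|$. For $j=1$ we are done. For $j\ge2$ we apply Theorem~\ref{SY}, using $\Theta_m\le\Theta_j$.
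\end{proof}

\begin{Proposition}\label{width}
$\E\ge\A_{\min}(m)$.
\end{Proposition}

\begin{proof}
We use Allen--Cahn min-max theory, in the manner of \cite{Gu,GG}. Let $Q$ be a multiple of $(1-u^2)^2$ on $[-2,2]$, normalized by $\int_{-1}^1\sqrt{2Q}=1$. Extend it to a smooth even function with $Q''$ between two positive constants for $|u|\ge2$. Put
\[
\mathcal F_\epsilon(u)=\int_{S^{m+1}}\frac\epsilon2|\nabla u|^2+\frac{Q(u)}\epsilon,\qquad
\omega_\epsilon=\inf_\gamma\max\,\mathcal F_\epsilon\circ\gamma ,
\]
where $\gamma$ runs over the odd continuous maps $S^{m+3}\to H^1(S^{m+1})$. The functional is even and satisfies the Palais--Smale condition. So $\omega_\epsilon$ is the energy of a critical point $u_\epsilon$, and $|u_\epsilon|\le1$ by the maximum principle.

\emph{Upper bound.} By truncating the one-dimensional solution, we obtain odd smooth functions $\chi_\epsilon$ with $\chi_\epsilon=1$ on $[\frac13,\infty)$ and
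\[
\int_\R\frac\epsilon2\chi_\epsilon'^2+\frac{Q(\chi_\epsilon)}\epsilon=1+o(1).
\]
For $(w,a)\in\overline{\mathbb B}\times[-2,2]$ let $u_{w,a}=\chi_\epsilon(\tau_w-a)$. Since $\E$ is M\"obius invariant, Lemma~\ref{density} applies to each $\tau_w$ with $w\in\mathbb B$. Its conclusion extends to $w\in\partial\mathbb B$ by Lemma~\ref{family}. As $|\nabla\tau_w|\le1$, we get
\[
\mathcal F_\epsilon(u_{w,a})\le(1+o(1))\,\E .
\]
We have $u_{w,\pm2}=\mp1$. So the family is defined on the suspension of $\overline{\mathbb B}$, which is a ball of dimension $m+3$. On the boundary of this ball it is odd, because $u_{-q,-a}=-u_{q,a}$ for $|q|=1$. It therefore extends to an odd map on $S^{m+3}$, continuous in $C^0$.

Apply the heat semigroup for a short time. The map stays odd and becomes continuous in $H^1$. The Dirichlet term does not increase, and the potential term changes by an arbitrarily small amount. Hence $\limsup_{\epsilon\to0}\omega_\epsilon\le\E$.

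\emph{Lower bound.} By the Borsuk--Ulam theorem, each $\gamma$ contains a function $u$ with $\int u\,dp=0$ and $\int u\,p\,dp=0$. Apply this to almost optimal maps $\gamma$ and let $\epsilon\to0$. The compactness and lower semicontinuity theorems of \cite{Mo} give a set of half the volume of the sphere, with center of mass at the origin, whose perimeter is at most $\liminf\omega_\epsilon$. This set is not a hemisphere. By the isoperimetric inequality, $\liminf\omega_\epsilon>|S^m|$.

\emph{Conclusion.} For bounded critical points of bounded energy, the energy measures converge along a subsequence to the weight of a stationary integral $m$-varifold (\cite{HT}; see \cite{Gu} for closed manifolds). We thus obtain such a varifold with mass in $(|S^m|,\E]$. By Lemma~\ref{varifold}, its mass is at least $\A_{\min}(m)$.
\end{proof}

\section{A balanced position}

Let $n=m+2$. On $[0,\frac\pi2]$ put
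\[
F(\vartheta)=\sin^2\vartheta-\frac{k+1}n,\qquad J_{k,l}(\vartheta)=\sin^k\vartheta\cos^l\vartheta .
\]
Extend $F$ by constants to a $C^1$ function on $\R$, and let $G=F'^2-2nF^2$. The maximum of $J_{k,l}$ is at $\vartheta_0=\arctan\sqrt{k/l}$. We set
\[
L=\frac{\int J_{k,l}}{\max J_{k,l}}=\frac{|S^{m+1}|}{\A_{k,l}} .
\]

We have $(J_{k,l}F')'=-2nJ_{k,l}F$. The functions $F\pm\frac1n$ satisfy the same equation with the weights $J_{k\mp1,l\pm1}$. Integration by parts gives
\begin{equation}\label{moments}
\int GJ_{k,l}=0,\qquad \int GJ_{k\mp1,l\pm1}=-\frac2n\int J_{k\mp1,l\pm1}.
\end{equation}
Define
\[
s=\sqrt{\frac kl}\,\frac{\int J_{k-1,l+1}}{\int J_{k,l}}
=\sqrt{\frac lk}\,\frac{\int J_{k+1,l-1}}{\int J_{k,l}}
=\frac{\sqrt{kl}\;\Gamma(\frac k2)\Gamma(\frac l2)}{2\,\Gamma(\frac{k+1}2)\Gamma(\frac{l+1}2)} .
\]
By the Cauchy--Schwarz inequality $s>1$. Our test function is
\[
g=1+\frac{n(s-1)}{2s}\,G .
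\]
The coefficient is chosen so that \eqref{moments} gives
\begin{equation}\label{critical}
\int gJ_{k,l}=\int J_{k,l},\qquad
\int gJ_{k,l}\,(\cot\vartheta-\cot\vartheta_0)=\int gJ_{k,l}\,(\tan\vartheta-\tan\vartheta_0)=0 .
\end{equation}
The function $g$ is a concave quadratic polynomial in the monotone function $F$. Hence $\{g\ge0\}$ is an interval. We write the negative part of $g$ as $g_1+g_2$. Here $g_1\ge0$ is nonincreasing and supported to the left of this interval, and $g_2\ge0$ is nondecreasing and supported to its right.

\begin{Lemma}\label{balance}
After a M\"obius transformation of $M$, there is $\beta\in\R$ such that
\[
\int F(\tau-\beta)\,dp=0,\qquad\int g(\tau-\beta)\,dp\ge|S^{m+1}| .
\]
\end{Lemma}

\begin{proof}
For $w\in\overline{\mathbb B}$, the function $\beta\mapsto\int F(\tau_w-\beta)\,dp$ is nonincreasing and changes sign. At any zero the integrand vanishes somewhere, and $F'>0$ there, so the derivative is negative. Hence there is a unique zero $\beta(w)$, and it is continuous in $w$ by Lemma~\ref{family}.

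Consider the continuous map $w\mapsto\int F(\tau_w-\beta(w))\,p\,dp\in\R^{m+2}$. It sends each $q\in\partial\mathbb B$ to a negative multiple of $q$. So it vanishes at some $w\in\mathbb B$, and we replace $M$ by $\Phi_w(M)$.

Now $f=F(\tau-\beta)$ is orthogonal to the constants and to the linear functions. The next eigenvalue of the Laplacian of $S^{m+1}$ is $2n$, so $\int|\nabla f|^2\ge2n\int f^2$. Since $|\nabla\tau|\le1$, this gives $\int G(\tau-\beta)\,dp\ge0$.
\end{proof}

From now on $M$ is in this position. In integrals with respect to $\alpha$, the functions $g,g_1,g_2$ are evaluated at $\alpha-\beta$. Define a function on $M$ by
\[
\Xi=\frac1L\left[\Big(\int_{I_k}gJ\,d\alpha\Big)_++\int_{I_{k-1}}g_1|J|\,d\alpha+\int_{I_{k+1}}g_2|J|\,d\alpha\right].
\]

\begin{Proposition}\label{count}
If $\dim H_k(U)=1$, then $\A_{k,l}\le\int_M\Xi\,dA$.
\end{Proposition}

\begin{proof}
Let $p$ be generic. Each $k$-cell in the filtration of $U$ by $h_p$ either kills a class of degree $k-1$ or creates a class of degree $k$. Call the cell at level $\tau(p)$ \emph{essential}; it creates a class. We use the standard pairing of cells in a filtered complex over a field \cite{Ba}. The killing $k$-cells are paired with distinct $(k-1)$-cells at lower levels. Since $\dim H_k(U)=1$, the creating $k$-cells other than the essential one are paired with distinct $(k+1)$-cells at higher levels.

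Give each $k$-cell a weight $\psi$, evaluated at its level: $g$ if it is essential, $-g_1$ if it kills, and $-g_2$ otherwise. By the monotonicity of $g_1$ and $g_2$,
\[
g(\tau(p)-\beta)\le\sum_{k\text{-cells}}\psi+\sum_{(k-1)\text{-cells}}g_1+\sum_{(k+1)\text{-cells}}g_2 .
\]
The type of a cell is locally constant in $p$, so $\psi$ is a measurable function of $(x,\alpha)$. Integrate over $p$ and use the area formula and Lemma~\ref{balance}. It remains to prove that, for almost every $x$,
\begin{equation}\label{needle}
\int_{I_k}\psi(x,\alpha)J\,d\alpha\le\Big(\int_{I_k}gJ\,d\alpha\Big)_+ .
\end{equation}

Fix $x$. Take $\alpha'<\alpha''$ with tangents in $I_k$, such that $p'=\Psi(x,\alpha')$ and $p''=\Psi(x,\alpha'')$ are generic. The balls $\{h_{p'}\le\alpha'\}\subset\{h_{p''}\le\alpha''\}$ are tangent at $x$. Let $X'\subset X''$ be their intersections with $U$. The local groups $H_k(X',X'\setminus x)$ and $H_k(X'',X''\setminus x)$ are one-dimensional. Both are generated by the same small disc in $M$, tangent at $x$ to the first $k$ principal directions. So the inclusion induces an isomorphism between them.

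The cell at $\alpha'$ creates a class exactly when some cycle $\zeta$ in $X'$ has nonzero image in the local group. In that case the cell at $\alpha''$ also creates a class, and $H_k(X'')$ is spanned by $\zeta$ and the image of $H_k(X''\setminus x)$.

Suppose in addition that the cell at $\alpha''$ is essential. Then $H_k(X''\setminus x)\to H_k(U)$ is zero, while $H_k(X'')\to H_k(U)$ is not. So $\zeta\ne0$ in $H_k(U)$. As $X'\setminus x\subset X''\setminus x$, the cell at $\alpha'$ is essential too.

We have shown that along the normal geodesic at $x$, a cell below an essential one is killing or essential, and a cell above an essential one is not killing.

If no essential cell on this geodesic has $g>0$, then $\psi\le0$ and \eqref{needle} holds. Otherwise, choose an essential cell with $g>0$. Below it we have $\psi\in\{g,-g_1\}$ and $-g_1\le g$. Above it we have $\psi\in\{g,-g_2\}$ and $-g_2\le g$. So $\psi\le g$, and \eqref{needle} holds again.
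\end{proof}

\section{Estimates along the normal geodesics}

In this section $m\to\infty$ and $1\le l/k\le13/7$, which is the range of Theorem~\ref{thB}. All estimates are uniform in this range, and $C,c$ denote positive constants independent of $m$.

Stirling's formula gives $s=1+\frac m{4kl}+O(m^{-2})$. Also $F(\vartheta_0)=O(1/m)$, $F'(\vartheta_0)^2=4kl/m^2$ and $|F'|\le1$. Hence
\begin{equation}\label{glimit}
g\big(\vartheta_0+r/\sqrt m\big)\to\tfrac32-r^2\ \text{ locally uniformly},\qquad
\big|g\big(\vartheta_0+r/\sqrt m\big)\big|\le C(1+r^2).
\end{equation}
Since $\{g\ge0\}$ is an interval, for large $m$ this function is negative for all $|r|\ge2$.

We first treat two principal curvatures. Suppose $\lambda_-<\lambda_+$, and let $\tilde J=\cos^m\alpha\,\tilde P(\tan\alpha)$. In the variable $\vartheta=\alpha-\beta$, it is a multiple of $\sin^k(\vartheta-\vartheta_1)\sin^l(\vartheta_2-\vartheta)$ on an interval $[\vartheta_1,\vartheta_2]$ of length less than $\pi$. Write its maximum point as $\vartheta_0+h/\sqrt m$, and let $u$ be the signed distance from that point. Then, for some $v>0$,
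\begin{equation}\label{profile}
\frac{\tilde J}{\max\tilde J}=\big(\cos u+v\sqrt{l/k}\,\sin u\big)^k\big(\cos u-v\sqrt{k/l}\,\sin u\big)^l
\end{equation}
on its support. So the quotient
\[
R_m(h,v)=\frac{\int g\tilde J\,d\alpha}{L\max\tilde J}
\]
depends only on $h$ and $v$. We use \eqref{profile} to define it for all $h\in\R$ and $v\ge0$. The point $(h,v)=(0,1)$ corresponds to $J_{k,l}$.

\begin{Lemma}\label{two}
For large $m$ we have $R_m\le1$ everywhere. Moreover, for each $d>0$,
\[
\limsup_{m\to\infty}\ \sup_{|h|\ge d,\ v\ge0}R_m(h,v)<1 .
\]
\end{Lemma}

\begin{proof}
By \eqref{critical}, $R_m(0,1)=1$. The derivatives of $R_m$ with respect to $\vartheta_1$ and $\vartheta_2$ at $(0,\frac\pi2)$ are multiples of the last two integrals in \eqref{critical}. So $(0,1)$ is a critical point of $R_m$ for every $m$.

Put $u=r/\sqrt m$. The function \eqref{profile} is at most $e^{-r^2/2}$, it decreases in $v$, and it tends to $e^{-(1+v^2)r^2/2}$. In particular $\sqrt m\,L\to\sqrt\pi$. By \eqref{glimit} and dominated convergence,
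\[
R_m(h,v)\to R(h,v)=\sqrt2\,\sigma\big(\tfrac32-\sigma^2-h^2\big),\qquad\sigma=(1+v^2)^{-1/2},
\]
locally uniformly on $\R\times[0,\infty)$.

Near $(0,1)$ the convergence is in $C^2$. To see this, let the derivatives in $h$ and $v$ fall on the profile. Its derivatives of order at most two converge pointwise and are bounded by $Ce^{-r^2/4}$.

The function $R$ has its unique maximum at $(0,1)$, with value $1$ and negative definite Hessian. So for large $m$, $R_m$ is concave on a fixed disc about its critical point $(0,1)$, and $R_m\le1$ there. On compact sets not containing $(0,1)$ we have $\limsup_m\sup R_m<1$.

Finally, the positive part of the function in \eqref{glimit} is bounded and supported in $[-2,2]$. Hence $R_m\le\frac12$ for large $m$ as soon as $|h|$ or $v$ exceeds a fixed constant. Both claims follow.
\end{proof}

Next we compare general principal curvatures with this model. Let $I=[\lambda_{k-1},\lambda_{k+2}]$.

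\begin{Lemma}\label{general}
Fix $0<\delta<1$. There are numbers $\epsilon_m\to0$ with the following property. If $m$ is large and $E_k\ge\delta E>0$, then for some $\theta\in(0,1]$
\[
\sup_{t\in\R}\big|P(t)1_I(t)-\theta\tilde P(t)\big|\le\epsilon_m(E-\tilde E).
\]
\end{Lemma}

\begin{proof}
Constants here may depend on $\delta$. The statement is invariant under increasing affine changes of $t$. So we may assume that $\lambda_-=-a$ and $\lambda_+=b$, where $a=\sqrt{k/l}$ and $b=\sqrt{l/k}$. Then $\tilde P$ is largest at $0$, and $\tilde P\le\tilde Ee^{-cmt^2}$. By \eqref{Etilde} and \eqref{amgm},
\[
1+\tfrac12|\mathbf e|^2\le\big(1+|\mathbf e|^2/m\big)^{m/2}=E/\tilde E\le1/\delta .
\]
Thus $|\mathbf e|$ is bounded, and it is enough to bound the supremum by $o(1)|\mathbf e|^2\tilde E$.

Let $t_1\in I_k$ satisfy $P(t_1)=E_k$. Then $\tilde P(t_1)\ge\delta\tilde E$, so $t_1=O(m^{-1/2})$. Let $x_i$ be the quotient at $t_1$ of the $i$-th factor of $P$ by the $i$-th factor of $\tilde P$. These numbers are positive, have mean $1$, and have product at least $\delta$. Since $xe^{1-x}\le1$, each of them satisfies $x_ie^{1-x_i}\ge\delta$. Therefore $[-2d,2d]\subset I_k$ for a fixed $d>0$.

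Put $\theta=P(0)/\tilde P(0)$. Because the $e_i$ sum to zero in each group, we have $0\le1-\theta\le C|\mathbf e|^2$, and $|(\log(P/\tilde P))'|\le C|\mathbf e|^2$ on $[-d,d]$. So on this interval
\[
|P-\theta\tilde P|\le C|\mathbf e|^2|t|\tilde P\le Cm^{-1/2}|\mathbf e|^2\tilde E .
\]

Now let $|t|\ge d$. The term $(1-\theta)\tilde P$ is at most $C|\mathbf e|^2e^{-cm}\tilde E$, so we only need to estimate $P1_I-\tilde P$. We have $\lambda_{k-1}\ge-a-|\mathbf e|/(k-1)$ and $\lambda_{k+2}\le b+|\mathbf e|/(l-1)$. So we may assume that $t\in[-a-C/m,\,b+C/m]$.

For $\xi\in\mathbb C$, let $P_\xi$ be the polynomial $P$ with $\mathbf e$ replaced by $\xi\mathbf e$. If $|\xi\mathbf e|^2\le4/\delta$, the inequality of means, applied to the squared moduli of the factors, gives
\[
|P_\xi(t)|\le\Big((t+a)^2+\frac4{\delta k}\Big)^{k/2}\Big((b-t)^2+\frac4{\delta l}\Big)^{l/2}\le e^{-cm}\tilde E .
\]
The last step follows by taking $m$-th roots and using $|t|\ge d$. Since $\partial_\xi P_\xi=0$ at $\xi=0$, the Schwarz lemma yields
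\[
|P-P_0|\le C|\mathbf e|^2e^{-cm}\tilde E .
\]
On $I\cap[-a,b]$ this is the required estimate, because $P_0=\tilde P$ there. A point lying in just one of $I$ and $[-a,b]$ is within $|\mathbf e|$ of $-a$ or of $b$. Splitting off two of the corresponding factors of $P_0$ then gives $|P_0(t)|\le|\mathbf e|^2e^{-cm}\tilde E$, with a smaller $c$. This completes the proof.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorems~\ref{thA} and \ref{thC}]
By \eqref{norm}, \eqref{amgm} and Proposition~\ref{width},
\[
c_k\W(M)\ge\int_M\tilde E\,dA\ge\E\ge\A_{\min}(m).
\]
Lemma~\ref{areas} and \eqref{norm} now give Theorem~\ref{thC}. If $l\le k+1$, then $\A_{\min}(m)=\A_{k,l}$, and we obtain the inequality of Theorem~\ref{thA}. Equality forces $\tilde E=E$ everywhere, and Lemma~\ref{rigid} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thB}]
Suppose that the theorem is false. Then there is a sequence of hypersurfaces with $m\to\infty$ and $1\le l/k\le13/7$, none M\"obius equivalent to $W_{k,l}$, such that
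\begin{equation}\label{contra}
\int_ME\,dA\le\A_{k,l}.
\end{equation}
We may assume that $l/k\to\varrho$. By Lemmas~\ref{areas} and \ref{density}, $\dim H_k(U)=1$. Put each $M$ in the position of Lemma~\ref{balance}, so that Proposition~\ref{count} holds. Let $z_m=\sqrt m\,(\beta+\vartheta_0)$.

\emph{Step 1: $z_m$ is bounded.} By Lemma~\ref{density} and \eqref{contra}, the distribution of $r=\sqrt m\,\tau$ under the normalized volume has density at most $e^{-r^2/2}/(\sqrt m\,L)$. Since $F$ is $1$-Lipschitz and $F(\tau-\beta)$ has mean zero, we get
\[
|F(\vartheta_0-z_m/\sqrt m)|=|F(-\beta)|\le C/\sqrt m .
\]
The function $F$ is monotone, $F(\vartheta_0)=O(1/m)$, and $F'\ge c$ near $\vartheta_0$. So $z_m$ is bounded, and we may assume that $z_m\to z$.

By \eqref{glimit}, $L^{-1}\int|g|\cos^m\alpha\,d\alpha$ is now bounded. Also
\[
\frac{c_{k-1}}{c_k}\to K:=\varrho\,e^{(\varrho-1/\varrho)/2},\qquad\frac{c_{k+1}}{c_k}\to\frac1K .
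\]
Hence \eqref{amgm} gives $\Xi\le CE$ everywhere.

Fix $\delta\in(0,1)$, and consider a point with $E_k\ge\delta E>0$. The maximum of $\tilde J$ is at $\alpha=(z_m+h)/\sqrt m$, so $\max\tilde J\le e^{-(z_m+h)^2/2}\tilde E$. Since $P<0$ on $I_{k\pm1}$, Lemma~\ref{general} bounds both $|P1_{I_k}-\theta\tilde P|$ and $|P|1_{I_{k\pm1}}$. Therefore
\begin{equation}\label{good}
\Xi\le e^{-(z_m+h)^2/2}\,R_m(h,v)_+\,\tilde E+C\epsilon_m(E-\tilde E).
\end{equation}

\emph{Step 2: $z=0$.} Suppose that $z\ne0$, and take $\delta=\frac12$. Apply Lemma~\ref{two} in \eqref{good}, treating $|h|\ge|z|/2$ and $|h|<|z|/2$ separately. We find a fixed $\eta<1$ such that, for large $m$, $\Xi\le\eta E$ wherever $E_k\ge E/2$. At the other points $\Xi\le CE\le2C(E-E_k)$. By Proposition~\ref{count} and \eqref{contra},
\[
\A_{k,l}\le\eta\,\A_{k,l}+2C(\A_{k,l}-\E).
\]
But $\E\ge e^{-1/(12k)}\A_{k,l}$ by Proposition~\ref{width} and Lemma~\ref{areas}. This is a contradiction for large $m$.

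\emph{Step 3: a sharp pointwise inequality.} Since $z=0$, for $i=1,2$ we have
\[
\frac1L\int g_i\cos^m\alpha\,d\alpha\to T:=\frac1{\sqrt\pi}\int_{\sqrt{3/2}}^\infty\big(r^2-\tfrac32\big)e^{-r^2/2}\,dr=0.2483\ldots<\frac14 .
\]
From $1\le\varrho\le13/7$ we get $1\le K<3.6$, and so $T(K+1/K)<0.97$. At points with $E_k\le\delta E$, \eqref{amgm} gives
\[
\Xi\le\big(C\delta+T(K+1/K)+o(1)\big)E,
\]
where $C$ does not depend on $\delta$. Fix $\delta$ so small that the right side is at most $0.99E$ for large $m$. At all other points, \eqref{good} and Lemma~\ref{two} give
\[
\Xi\le\tilde E+\tfrac12(E-\tilde E)
\]
for large $m$. In both cases $\Xi\le E-0.01(E-\tilde E)$.

Proposition~\ref{count} and \eqref{contra} now yield
\[
\A_{k,l}\le\A_{k,l}-0.01\int_M(E-\tilde E)\,dA .
\]
Thus $\tilde E=E$ everywhere. By Lemma~\ref{rigid}, $M$ is M\"obius equivalent to $W_{k,l}$, which is a contradiction.
\end{proof}

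\begin{Remark}\label{indep}
In this proof only Step~2 uses Theorem~\ref{SY}, and that step can be omitted when $l\le1.1k$. Indeed, $z$ is the limit of the means of $r$, because $F(\tau-\beta)$ has mean zero. The density bound in Step~1 then gives
\[
|z|\le\frac1{\sqrt\pi}\int\big(r+\tfrac12\big)_+e^{-r^2/2}\,dr-\frac12<\frac12 .
\]
The two limits in Step~3 have sum $\pi^{-1/2}\int((r-z)^2-\frac32)_+e^{-r^2/2}\,dr$. This is even and convex in $z$, and it equals $0.74\ldots$ at $z=\frac12$. Since $K<1.22$, we may replace $T(K+1/K)$ by $0.75K<0.97$, and the rest of Step~3 is unchanged.
\end{Remark}

\end{document}
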